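# Shuffling Is Universal Even Under Collusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a one-round shuffle protocol, an analyzer who colludes with some users can evaluate the target function on the honest users' inputs together with any inputs it chooses for the colluders. We prove that every finite function can be computed with no further leakage. Security is statistical, holds against all coalitions at once, and needs no setup or shared randomness. In cryptographic terms, every function has a statistically secure *robust additive randomized encoding*. Previous general constructions either did not provide this resistance to collusion or relied on program obfuscation.

The theorem characterizes robust shuffle differential privacy and gives best-possible information-theoretic multiparty computation for every function. Separately, we prove the tight lower bound for private-coin uniformity testing under approximate robust shuffle privacy, answering a question of Canonne and Lyu.

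## 1. Introduction

In the shuffle model, each user sends randomized messages and the analyzer sees only their multiset. Canonne and Lyu [CL], following Balcer, Cheu, Joseph and Mao [BCJM], study uniformity testing in the *robust* version of the model, where privacy must survive the corruption of other users. Behind that work lies a general question: what can one round of shuffling do when the analyzer colludes with users?

### 1.1 The problem

Let $f:X=X_1\times\dots\times X_n\to Y$ be a function between finite nonempty sets. For a nonempty set $H\subseteq[n]$ of honest users, the *residual function* of $x_H=(x_i)_{i\in H}$ is $f(x_H,\cdot)$. Write $x_H\equiv x'_H$ when the two residual functions are equal. For $H=[n]$ this means $f(x)=f(x')$.

Each user $i$ independently runs a randomizer $R_i(x_i)$. We consider two kinds of protocol.

- In a *shuffle protocol*, $R_i$ outputs a multiset of messages, and $\mathrm{View}(x_H)$ is the multiset union over $i\in H$.
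- In an *XOR protocol*, $R_i$ outputs a vector in $\mathbb F_2^B$, and $\mathrm{View}(x_H)$ is the sum over $i\in H$.

Whatever the users outside $H$ send, the analyzer sees only a post-processing of $\mathrm{View}(x_H)$.

**Definition.** A protocol is *$\eta$-robust for $f$* if:

1. a decoder recovers $f(x)$ from $\mathrm{View}(x)$ with probability at least $1-\eta$, for every $x$;
2. $d_{TV}(\mathrm{View}(x_H),\mathrm{View}(x'_H))\le\eta$ for every nonempty $H$ and all $x_H\equiv x'_H$.

By condition 2, the view can be simulated from the residual function: run the protocol on a fixed input with that residual function. One cannot leak less, because a coalition can add messages for inputs of its choice to $\mathrm{View}(x_H)$ and decode. A robust XOR protocol is a statistically secure *robust additive randomized encoding* (robust ARE) in the sense of Halevi, Ishai, Kushilevitz and Rabin [HIKR23].

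### 1.2 Best previous results

- Ishai, Kushilevitz, Ostrovsky and Sahai [IKOS] showed that shuffling securely computes sums.
- [HIKR23] gave information-theoretic encodings for special functions, such as capped sums. For general functions they obtained robust ARE in the ideal obfuscation model. Bitansky and Freizeit [BF] obtained computationally secure robust ARE from indistinguishability obfuscation and a further primitive.
- Bitansky, Erabelli, Garg and Ishai [BEGI] proved that every function has a statistically secure ARE. This is condition 2 for $H=[n]$, where the analyzer colludes with nobody.
- General information-theoretic results with collusion were known in stronger models: with a trusted dealer of correlated randomness [BGI+], or with two rounds and an honest majority [BHNS].

To my knowledge, the existence of statistical robust ARE for all functions was open. So was its interactive consequence, *best-possible information-theoretic MPC*, which [HIKR18] introduced and achieved for special classes of functions.

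### 1.3 New results

**Theorem 1 (Main theorem).** For every finite function $f$ and every $\eta\in(0,1/2]$, there are

(a) an $\eta$-robust XOR protocol for $f$ with $O_f(\log^2(1/\eta))$ bits per user, and

(b) an $\eta$-robust shuffle protocol for $f$ with $O_f(\log^3(1/\eta))$ messages per user.

This is a feasibility theorem. The constants depending on $f$ and $n$ are enormous, and I make no efficiency claim about them. As usual in this model, correctness assumes that all users follow the protocol.

The theorem extends to users who all run the same randomizer, as in [CL]. A shuffler can then perform any commutative aggregation as securely as it performs addition.

**Corollary 2.** Let $M$ be a finite commutative monoid, $n\ge1$ and $\eta>0$. There is a single shuffle randomizer $R$ such that, for all $1\le m\le n$ and $a_1,\dots,a_m\in M$, the union of $R(a_1),\dots,R(a_m)$

- determines $a_1\cdots a_m$ with probability at least $1-\eta$, and
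- can be simulated within distance $\eta$ from $(m,\,a_1\cdots a_m)$.

Next we characterize robust privacy. A shuffle protocol is *$(\varepsilon,\delta,m)$-robustly private* if $x_H\mapsto\mathrm{View}(x_H)$ is $(\varepsilon,\delta)$-differentially private (DP) whenever $|H|\ge m$.

In a *curator mechanism*, each user independently draws $r_i$ from a distribution on a finite set that depends on $x_i$. A trusted curator then releases $F(r_1,\dots,r_n)$, for an arbitrary function $F$, and the result may be post-processed. Call the mechanism *$(\varepsilon,\delta,m)$-residually private* if the map from $x_H$ to the random table $F(r_H,\cdot)$ is $(\varepsilon,\delta)$-DP whenever $|H|\ge m$.

**Corollary 3.** Every $(\varepsilon,\delta,m)$-robustly private shuffle protocol with finitely supported randomizers is an $(\varepsilon,\delta,m)$-residually private curator mechanism. Conversely, for every $\eta>0$, every such mechanism is implemented within distance $\eta$ by an $(\varepsilon,\delta+\eta,m)$-robustly private shuffle protocol with the same users. If $F$ is symmetric and all users sample by the same rule, the protocol can use a single randomizer.

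**Corollary 4 (Best-possible information-theoretic MPC).** For every finite $f$ and $\eta>0$, there is a protocol over private channels that computes $f$ with error at most $\eta$ and has the following semi-honest security, with simulation error at most $\eta$:

- a coalition of fewer than $n/2$ parties learns only its own inputs and the output;
- any coalition learns only its own inputs and the residual function.

Finally, [CL] ask for lower bounds on uniformity testing under approximate privacy, and whether tight bounds can be proved without reductions from local privacy or pan-privacy. A *uniformity tester* receives one i.i.d. sample per user from a distribution $p$ on $[k]$. With probability at least $2/3$, it must accept if $p$ is uniform and reject if $p$ is more than $\alpha$ from uniform in total variation.

**Theorem 5.** Let $k,n\ge2$, $0<\alpha\le1/8$ and $0<\varepsilon\le1$. Consider a private-coin shuffle uniformity tester whose $n$ users run a common randomizer, with any number of messages from a countable alphabet. If the view of $\lfloor n/2\rfloor$ users is $(\varepsilon,\delta)$-DP, then
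$$n\ \ge\ \frac{k^{3/4}}{96\,\alpha\,(\varepsilon+\delta\sqrt k)}.$$

For $\delta\le\varepsilon/\sqrt k$, this and the non-private bound [Pan] give
$$n=\Omega\!\left(\frac{k^{3/4}}{\alpha\varepsilon}+\frac{\sqrt k}{\alpha^2}\right).$$
This matches the private-coin upper bound of Cheu and Yan [CY], and that of [CL] up to $\sqrt{\log(1/\delta)}$. Both upper bounds are stated for Poissonized samples. The multi-message lower bounds discussed in [CL] require $\delta=0$. For $\delta>0$, [CL] have only a single-message bound, without the factor $1/\varepsilon$.

### 1.4 Outline

Section 2 reduces Theorem 1 to an exact statement about algebras whose variables square to zero. That statement is proved by induction on the number of users, in two steps. Section 3 shows how to erase partial inputs that have no accepting completion. Section 4 uses a finite group to give the users labels for which acceptance is a system of pairwise equality tests. Only partial inputs with no accepting completion can then leak. Section 5 proves the corollaries. Section 6, which is independent of the rest, proves Theorem 5.

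## 2. From algebra to protocols

A *square-free algebra* is a commutative algebra
$$Z=\mathbb R[t_1,\dots,t_D]/(t_1^2,\dots,t_D^2).$$
It has the basis $t_S=\prod_{d\in S}t_d$, for $S\subseteq[D]$. A tensor product of square-free algebras is square-free, and a tensor product of nonzero elements is nonzero.

Given maps $u_i:X_i\to Z$, write $u(x_H)=\prod_{i\in H}u_i(x_i)$.

**Theorem 6.** For every $f:X\to\{0,1\}$ there are a square-free algebra $Z$, maps $u_i:X_i\to Z$ and a nonzero $\omega\in Z$ such that

- (R1) $u(x)=f(x)\,\omega$ for all $x\in X$;
- (R2) $u(x_H)=u(x'_H)$ whenever $H\neq\emptyset$ and $x_H\equiv x'_H$.

We call $(u,\omega)$ a *representation* of $f$. We first deduce Theorem 1 from Theorem 6.

### Proof of Theorem 1(a)

It suffices to treat Boolean $f$. For general $f$, run independent protocols with error $\eta/|Y|$ for the indicators $\mathbf 1[f=y]$. Inputs that are equivalent for $f$ are equivalent for every indicator.

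Take a representation of $f$. Rescale each map $u_i$, and $\omega$ accordingly, so that all coefficients of all $u_i(x_i)$ have absolute value at most $2^{-D}$.

**A signed measure whose square is almost zero.** On $\mathbb F_2^\ell\times\mathbb F_2^\ell$, with $\ell\geq1$, let $q(y_1,y_2)=\langle y_1,y_2\rangle$ be the inner-product function. Put
$$\kappa=4^{-\ell},\qquad \tau(y)=\kappa\,(-1)^{q(y)}.$$
Then $\|\tau\|_1=1$. For $z\ne0$, the function $y\mapsto q(y)+q(y+z)$ is affine and nonconstant. Hence
$$\tau*\tau=\kappa\,\mathbf 1_0,$$
where $\mathbf 1_0$ is the unit mass at zero.

Let $V=(\mathbb F_2^{2\ell})^D$. Let $\tau_d$ be the signed measure on $V$ that is $\tau$ in block $d$ and $\mathbf 1_0$ in the other blocks. For $S\subseteq[D]$, let $\tau_S$ be the convolution of the $\tau_d$ with $d\in S$. Define a linear map $\Phi$ from $Z$ to signed measures on $V$ by $\Phi(t_S)=\tau_S$.

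Let $\mu_{x_H}$ be the convolution of the measures $\Phi(u_i(x_i))$, for $i\in H$. Expand it as a polynomial in $\tau_1,\dots,\tau_D$. The absolute values of the coefficients sum to at most 1. The square-free terms give $\Phi(u(x_H))$, and every other monomial has norm at most $\kappa$. Therefore
$$\|\mu_{x_H}-\Phi(u(x_H))\|_1\le\kappa. \tag{1}$$

Choose $S$ maximal under inclusion such that the coefficient $\omega_S$ is nonzero. On points of $V$ whose set of nonzero blocks is exactly $S$, only $\tau_S$ contributes to $\Phi(\omega)$. Thus
$$\|\Phi(\omega)\|_1\ge|\omega_S|(1-\kappa)^{|S|}\ge c:=|\omega_S|(3/4)^D. \tag{2}$$
The constant $c>0$ does not depend on $\ell$.

**The randomizers.** The probability measure $\nu=2^{-D}\sum_S|\tau_S|$ satisfies $|\Phi(u_i(x_i))|\le\nu$ pointwise. So user $i$ can output $(a,b)\in V\times\mathbb F_2$ with probability
$$\tfrac12\big(\nu(a)+(-1)^b\,\Phi(u_i(x_i))(a)\big).$$
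When these laws are convolved, the mixed terms cancel on summing over the sign bits. The sum over $H$ therefore has law
$$\tfrac12\big(\nu^{*|H|}(a)+(-1)^b\mu_{x_H}(a)\big).$$
By (R2) and (1), equivalent inputs give laws at total variation distance at most $\kappa$.

For $H=[n]$, consider the statistic $(-1)^b\,\mathrm{sign}(\Phi(\omega)(a))\in[-1,1]$. By (R1) and (1), its mean is within $\kappa$ of $f(x)\|\Phi(\omega)\|_1$.

Run $r=\lceil32c^{-2}\ln(1/\eta)\rceil$ independent copies, with the least $\ell$ for which $\kappa\le\min(c/4,\eta/r)$. Decode to 1 if the average statistic exceeds $c/2$. By (2) and Hoeffding's inequality, the error is at most $e^{-rc^2/32}\le\eta$. Equivalent inputs give views at distance at most $r\kappa\le\eta$. Each user sends $r(2\ell D+1)=O_f(\log^2(1/\eta))$ bits. ∎

### Proof of Theorem 1(b)

Reducing summation to shuffling goes back to [IKOS]. We give a short version that, as in [CY], encodes a value as the residue of a message count.

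Start with an $(\eta/2)$-robust XOR protocol on $B$ bits. If bit $j$ of a user's encoding is $b$, the user sends $N$ copies of the symbol $j$, where $N$ is $\mathrm{Bin}(T,1/2)$ conditioned on $N\equiv b\pmod 2$. These draws are independent. The parities of the total counts give the XOR, so correctness is preserved.

The generating function of $N$ is
$$\Big(\frac{1+z}2\Big)^T+(-1)^b\Big(\frac{1-z}2\Big)^T.$$
Multiply these functions over $i\in H$ and expand. The two unmixed terms depend only on $|H|$ and the XOR of the bits. Each mixed term contains the factor $((1-z^2)/4)^T$, whose coefficients have $\ell_1$ norm $2^{-T}$. Its other factors have norm 1.

Hence any two tuples of encodings on $H$ with the same XOR give views at distance at most $B2^{n-T}$. Take $T=n+\lceil\log_2(2B/\eta)\rceil$. If $x_H\equiv x'_H$, the two XORs can be coupled to agree with probability at least $1-\eta/2$, so the shuffled views are within $\eta$. Each user sends at most $BT$ messages. ∎

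## 3. Erasing dead tuples

Let $h:\Lambda_1\times\dots\times\Lambda_n\to\{0,1\}$ be a finite function. Call a partial tuple $\sigma_H$ *dead* if $h(\sigma_H,\cdot)$ is identically zero, and *live* otherwise.

**Lemma 7.** Assume Theorem 6 for all functions of fewer than $n$ arguments. Let $w_i$ be maps from $\Lambda_i$ to a square-free algebra such that $w(\sigma)=h(\sigma)\omega$ for all full tuples $\sigma$, where $\omega\ne0$. Then there are maps $w'_i$ to a square-free algebra, and $\omega'\neq0$, such that

1. $w'(\sigma)=h(\sigma)\omega'$ for all full tuples;
2. $w(\sigma_H)=w(\sigma'_H)$ implies $w'(\sigma_H)=w'(\sigma'_H)$;
3. $w'(\sigma_H)=0$ for every dead $\sigma_H$ with $H\ne\emptyset$.

*Proof.* For tuples on the same nonempty set, write $\sigma_H\sim\sigma'_H$ if $w(\sigma_H)=w(\sigma'_H)$. This relation stays fixed throughout the proof. It is preserved when the same entries are appended to both tuples. Since $\omega\neq0$, each class is entirely dead or entirely live.

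Call a family of maps *admissible* if it satisfies 1 and 2. The family $w$ is admissible and vanishes on dead full tuples. We process the remaining dead classes one at a time, in order of nonincreasing $|H|$. We maintain an admissible family $u$ that vanishes on all processed classes.

Let $\mathfrak m$ be the next class, on a set $H\subsetneq[n]$. First multiply each $u_j$ by its own new square-zero variable $z_j$. This preserves admissibility and all vanishing. Let $Z$ be the resulting algebra, let $\omega_u\neq 0$ be the element in property 1, and let $s$ be the common value of $u$ on $\mathfrak m$. Then
$$s\cdot u_j(\sigma_j)=0\qquad\text{for every }j\in[n]\text{ and }\sigma_j\in\Lambda_j. \tag{3}$$
For $j\in H$, this holds because $z_j^2=0$. For $j\notin H$, the product is the value of $u$ on a longer dead tuple, where $u$ already vanishes.

The indicator of $\mathfrak m$ is a function of $|H|<n$ arguments. Let $(v,\lambda)$ be a representation of it in an algebra $Z'$. If $J\subseteq H$ and $\sigma_J\sim\sigma'_J$, the two tuples have the same residual function for this indicator. So $v(\sigma_J)=v(\sigma'_J)$.

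We now work in $Z^{\otimes H}\otimes Z'$, with one copy of $Z$ for each member of $H$. Define:

- $s_i\in Z^{\otimes H}$, for $i\in H$, to have $s$ in slot $i$ and $1$ in the other slots;
- $U_j(\sigma_j)=u_j(\sigma_j)^{\otimes H}$, for $j\in[n]$;
- $c_{i_0}=-\lambda$ for one fixed $i_0\in H$, and $c_j=1$ for all other $j\in[n]$.

By (3), $s_iU_j(\sigma_j)=0$ for all $i\in H$ and $j\in[n]$. Also $\prod_{i\in H}s_i=s^{\otimes H}$. Set
$$u'_j(\sigma_j)=\begin{cases}U_j(\sigma_j)\otimes c_j+s_j\otimes v_j(\sigma_j),&j\in H,\\ U_j(\sigma_j)\otimes c_j,&j\notin H.\end{cases}$$
In a product of these elements, every term that mixes the two kinds of summand vanishes. So for nonempty $J$,
$$u'(\sigma_J)=u(\sigma_J)^{\otimes H}\otimes\prod_{j\in J}c_j\ +\ \Big(\prod_{j\in J}s_j\Big)\otimes v(\sigma_J), \tag{4}$$
where the second term is present only if $J\subseteq H$. We read off what is needed from (4).

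- Both terms are constant on $\sim$-classes, which gives property 2.
- For $J=[n]$ the second term is absent. Thus $u'(\sigma)=h(\sigma)\,\omega_u^{\otimes H}\otimes(-\lambda)$, which gives property 1.
- On $\mathfrak m$, the value is $s^{\otimes H}\otimes(-\lambda+\lambda)=0$.
- On an earlier class, the first term vanishes and $|J|\ge|H|$. Either $J\not\subseteq H$, or $J=H$ and the tuple lies outside $\mathfrak m$, so that $v(\sigma_J)=0$. In both cases the value is zero.

Replace $u$ by $u'$ and continue. There are finitely many classes, so the process ends with the required $w'$. ∎

## 4. Proof of Theorem 6

We use induction on $n$. For $n=1$, the hypothesis of Lemma 7 is vacuous. If $f$ is identically zero, take all $u_i=0$ and $\omega=1$. Otherwise fix $x^0$ with $f(x^0)=1$.

### 4.1 A finite group of moves

Let $\mathcal F$ be the family of nonempty subsets of $[n]$, which we call *types*. For $K\in\mathcal F$, let $G_K$ be the group of permutations of $X_K=\prod_{i\in K}X_i$ that preserve each $\equiv$-class. It acts on $X$ by changing only the coordinates in $K$, and this action preserves $f$.

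We need a group generated by these moves in which deleting all moves of one type from a word is well defined. Such *retractable* groups appear in work of Auinger, Bitterlich and Otto [ABO], following Otto's use of finite groups to build hypergraph covers [Ott].

For $g\in G_K$, define $\hat g\in\prod_{\mathcal A\subseteq\mathcal F}\mathrm{Sym}(X)$ by
$$\hat g_{\mathcal A}=\begin{cases}g,&K\in\mathcal A,\\ \mathrm{id},&K\notin\mathcal A.\end{cases}$$
Call $\hat g$ a *generator of type $K$*. Let $\Gamma$ be the finite group generated by the generators of all types. It acts on $X$ through the coordinate $\mathcal A=\mathcal F$. Generators of disjoint types commute.

Define $\rho_K$ by $\rho_K(\gamma)_{\mathcal A}=\gamma_{\mathcal A\setminus\{K\}}$. This homomorphism sends generators of type $K$ to $1$ and fixes generators of all other types. So the $\rho_K$ are commuting idempotent endomorphisms of $\Gamma$.

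Let $\Gamma_{\mathcal A}$ be the subgroup generated by the types in $\mathcal A$. Then
$$\Gamma_{\mathcal A}=\{\gamma\in\Gamma:\rho_K(\gamma)=\gamma\text{ for all }K\notin\mathcal A\}. \tag{5}$$
The inclusion $\subseteq$ is clear. For $\supseteq$, apply all the $\rho_K$ with $K\notin\mathcal A$ to a word for $\gamma$.

Let $P_i$ be the subgroup generated by the types that do not contain $i$. We use three facts.

- **(P1)** Every $\rho_K$ maps $P_i$ into itself. If $i\in K$, it fixes $P_i$ pointwise.
- **(P2)** By (5), $\bigcap_{i\in H}P_i$ is generated by the types disjoint from $H$. It therefore commutes with every generator of type $H$.
- **(P3)** In particular, $\bigcap_{i=1}^nP_i=\{1\}$. So cosets $P_1\gamma_1,\dots,P_n\gamma_n$ have at most one common element.

Define
$$e_K(\gamma)=\rho_K(\gamma)^{-1}\gamma.$$
Directly from the definition,
$$\rho_K(e_K(\gamma))=1,\qquad e_K(\rho_L(\gamma))=\rho_L(e_K(\gamma)), \tag{6}$$
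$$e_K(p\gamma)=e_K(\gamma)\quad\text{whenever }\rho_K(p)=p. \tag{7}$$
By (P1) and (7), if $i\in K$ then $e_K(\gamma)$ depends only on the coset $P_i\gamma$.

### 4.2 The gluing lemma

Call $(\gamma_1,\dots,\gamma_n)\in\Gamma^n$ *consistent* if $e_K(\gamma_i)=e_K(\gamma_j)$ for every type $K$ and all $i,j\in K$.

**Lemma 8.** The cosets $P_1\gamma_1,\dots,P_n\gamma_n$ have a common element if and only if $(\gamma_1,\dots,\gamma_n)$ is consistent.

*Proof.* A common element gives consistency by (P1) and (7). For the converse, we prove the following by induction on $|\mathcal A|$:

> If a consistent tuple has all its entries in $\Gamma_{\mathcal A}$, then some $\gamma\in\Gamma_{\mathcal A}$ satisfies $\gamma_i\in P_i\gamma$ for all $i$.

The case $\mathcal A=\emptyset$ is trivial. By (6), applying any $\rho_L$ to all entries preserves consistency. Consider the graph on $\mathcal A$ in which two types are adjacent when they intersect.

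*Case 1: the graph is disconnected.* Split $\mathcal A$ into nonempty parts $\mathcal B$ and $\mathcal B'$ with no edge between them. Then $\Gamma_{\mathcal B}$ and $\Gamma_{\mathcal B'}$ commute. Hence $\gamma_i=\beta_i\beta'_i$, where $\beta_i\in\Gamma_{\mathcal B}$ is obtained from $\gamma_i$ by applying all $\rho_K$ with $K\in\mathcal B'$, and $\beta'_i\in\Gamma_{\mathcal B'}$ by applying all $\rho_K$ with $K\in\mathcal B$.

Both $(\beta_i)$ and $(\beta'_i)$ are consistent. By induction there are $\beta\in\Gamma_{\mathcal B}$ and $\beta'\in\Gamma_{\mathcal B'}$ such that
$$\beta_i=p_i\beta,\qquad \beta'_i=p'_i\beta',\qquad p_i\in P_i\cap\Gamma_{\mathcal B},\quad p'_i\in P_i\cap\Gamma_{\mathcal B'}.$$
Then $\gamma_i=p_ip'_i\,\beta\beta'$, so $\gamma=\beta\beta'$ works.

*Case 2: the graph is connected.* For each $K\in\mathcal A$, apply the induction hypothesis to $(\rho_K(\gamma_i))_i$. This gives $\beta_K\in\Gamma_{\mathcal A\setminus\{K\}}$ with $\rho_K(\gamma_i)\in P_i\beta_K$ for all $i\in[n]$.

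For $K,L\in\mathcal A$, both $\rho_L(\beta_K)$ and $\rho_K(\beta_L)$ lie in all the cosets $P_i\,\rho_K\rho_L(\gamma_i)$. By (P3),
$$\rho_L(\beta_K)=\rho_K(\beta_L). \tag{8}$$

Let $\bar e_K$ be the common value of $e_K(\gamma_i)$ for $i\in K$, and put $\gamma^K=\beta_K\bar e_K\in\Gamma_{\mathcal A}$. By (6), $\rho_K(\gamma^K)=\beta_K$. Moreover,
$$\gamma_i=\rho_K(\gamma_i)\,\bar e_K\in P_i\gamma^K\qquad\text{for }i\in K. \tag{9}$$

Suppose $K,L\in\mathcal A$ share an element $i$. By (9), the element $p=\gamma^K(\gamma^L)^{-1}$ lies in $P_i$. By (P1), it is fixed by both $\rho_K$ and $\rho_L$. So by (8),
$$p=\rho_K\rho_L(p)=\rho_L(\beta_K)\,\rho_K(\beta_L)^{-1}=1.$$
By connectivity, all the $\gamma^K$ equal a single element $\gamma$.

If $i$ belongs to some type in $\mathcal A$, then (9) gives $\gamma_i\in P_i\gamma$. Otherwise $\Gamma_{\mathcal A}\subseteq P_i$, and the same conclusion is immediate. ∎

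### 4.3 Labels and equality tests

User $i$'s *labels* are the cosets $\Lambda_i=\{P_i\gamma:\gamma\in\Gamma\}$. Each label determines an input,
$$\pi_i(P_i\gamma)=(\gamma x^0)_i.$$
This is well defined because $P_i$ never changes coordinate $i$.

Let $h(\sigma_1,\dots,\sigma_n)=1$ if the cosets $\sigma_i$ have a common element, and $0$ otherwise. The live tuples for $h$ on a set $H$ are exactly the tuples
$$\sigma_H(\gamma):=(P_i\gamma)_{i\in H},\qquad\gamma\in\Gamma.$$

For each pair $i<j$, both users can compute the list $(e_K)_{K\supseteq\{i,j\}}$ from their own labels. By Lemma 8, $h=1$ exactly when the two lists agree for every pair.

Equality is easy to express in a square-free algebra. Let $E_{ij}$ be the finite set of possible lists for the pair $i<j$. Introduce a new variable $t_{ij,e}$ for each $e\in E_{ij}$, and put
$$a_{ij}(e)=t_{ij,e},\qquad b_{ij}(e)=\prod_{e'\ne e}t_{ij,e'},\qquad\omega_{ij}=\prod_{e}t_{ij,e}.$$
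Then $a_{ij}(e)\,b_{ij}(e')=\mathbf 1[e=e']\,\omega_{ij}$.

Let $w_i(\sigma_i)$ be the product of the $a_{ij}$ for $j>i$ and the $b_{ji}$ for $j<i$, each evaluated at the list computed from $\sigma_i$. Then
$$w(\sigma)=h(\sigma)\prod_{i<j}\omega_{ij},$$
and the product on the right is nonzero.

The key invariance is that, for $g\in G_H$,
$$w(\sigma_H(\hat g\gamma))=w(\sigma_H(\gamma)). \tag{10}$$
Indeed, a pair inside $H$ contributes $\omega_{ij}$ to both sides. A pair with exactly one member in $H$ contributes a factor that depends only on values $e_K$ with $K\not\subseteq H$. For such $K$ we have $\rho_K(\hat g)=\hat g$, so $e_K(\hat g\gamma)=e_K(\gamma)$ by (7).

### 4.4 The representation

Apply Lemma 7 to $h$ and $w$, using the induction hypothesis, to obtain $w'$ and $\omega'$. Define
$$u_i(x_i)=\sum_{\sigma_i:\ \pi_i(\sigma_i)=x_i}w'_i(\sigma_i).$$
Dead tuples contribute nothing to products, so
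$$u(x_H)=\sum_{\sigma_H\text{ live},\ \pi(\sigma_H)=x_H}w'(\sigma_H). \tag{11}$$

**Proof of (R1).** By (P3), the map $\gamma\mapsto\sigma_{[n]}(\gamma)$ is a bijection from $\Gamma$ to the live full tuples. Thus
$$u(x)=|\{\gamma:\gamma x^0=x\}|\cdot\omega'.$$
The orbit of $x^0$ is $f^{-1}(1)$, because every generator preserves $f$ and $G_{[n]}$ is transitive on $f^{-1}(1)$. So $u(x)=f(x)\,\omega$ with $\omega=|\mathrm{Stab}_\Gamma(x^0)|\,\omega'\neq0$.

**Proof of (R2).** Let $x_H\equiv x'_H$ be distinct, and let $g\in G_H$ be the transposition that exchanges them. Consider the map
$$\sigma_H(\gamma)\mapsto\sigma_H(\hat g\gamma)$$
on live tuples. It is well defined: if $\sigma_H(\gamma')=\sigma_H(\gamma)$, then $\gamma'=p\gamma$ with $p\in\bigcap_{i\in H}P_i$, and (P2) gives $\hat g\gamma'=p\hat g\gamma$.

The map is an involution. It exchanges the live tuples over $x_H$ with those over $x'_H$. It preserves $w$ by (10), and hence preserves $w'$ by property 2 of Lemma 7. So the sums (11) for $x_H$ and $x'_H$ are equal.

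This proves Theorem 6, and with it Theorem 1. ∎

## 5. Proofs of the corollaries

We may assume $\eta\le1/2$ throughout.

**Proof of Corollary 2.** Let $N=\lceil n^2/\eta\rceil$. Take an $(\eta/2)$-robust shuffle protocol for the product map $M^N\to M$. A user holding $a$ picks $i\in[N]$ uniformly, sends a separate tag message naming $i$, and sends $R_i(a)$.

Two tags collide with probability at most $\eta/2$. Given no collision, the set $H$ of tags is a uniform $m$-subset of $[N]$. Whichever user holds which tag, the residual function on $H$ is determined by $a_1\cdots a_m$. This gives the simulator. The decoder reads $H$ from the tags, runs the missing randomizers on the identity of $M$, and decodes. ∎

**Proof of Corollary 3.** Given a shuffle protocol, let $r_i$ be user $i$'s multiset and let $F$ be multiset union. The table $F(r_H,\cdot)$ is a function of $\mathrm{View}(x_H)$, so it is private.

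Conversely, let the users draw their $r_i$ and run an $\eta'$-robust shuffle protocol for $F$, with $\eta'=\eta/(1+e^\varepsilon)$. The view of $H$ is within $\eta'$ of a post-processing of $F(r_H,\cdot)$. For $|H|\ge m$, it is therefore $(\varepsilon,\delta+(1+e^\varepsilon)\eta')$-DP.

If $F$ is symmetric, use Corollary 2 instead. The monoid consists of multisets of at most $n$ values $r_i$, identified when they have the same size and the same residual function. The operation is union, with an absorbing element for unions of size above $n$. ∎

**Proof of Corollary 4.** The connection between robust ARE and this notion is due to [HIKR23], and we include the argument. We use the theorem of Ben-Or, Goldwasser and Wigderson [BGW]: over private channels, every finite function has a perfectly correct protocol that is perfectly secure against semi-honest coalitions of fewer than $n/2$ parties.

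Party $i$ computes its encoding $y_i$ from Theorem 1(a). It splits $y_i$ into uniform additive shares $y_{i1},\dots,y_{in}$ and sends $y_{ij}$ to party $j$. Party $j$ sets $s_j=\sum_iy_{ij}$. The parties then use [BGW] to compute the decoder's value on $\sum_js_j$.

Fix a coalition $C\ne[n]$ with complement $H$. The shares that $C$ receives from $H$ are uniform and independent of the encodings.

If $|C|<n/2$, the rest of its view can be simulated from its own $s_j$ and the decoded value. That value equals $f(x)$ except with probability $\eta$.

For arbitrary $C$, condition on the encodings and on all shares that $C$ sends or receives. The array $(y_{ij})_{i,j\in H}$ is uniform subject to its row sums. Its column sums are therefore uniform subject to their total. So the conditional law of $(s_j)_{j\in H}$ depends on the honest encodings only through $\sum_{i\in H}y_i$. A simulator samples this sum from the residual function, samples the shares and the $s_j$, and runs the rest of the protocol itself. ∎

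## 6. Proof of Theorem 5

We find a distribution at which the acceptance probability is strictly concave in many directions. We then bound this curvature using the privacy of two disjoint halves of the users. Restricting to a subspace of small eigenvalues is an idea from the private-coin lower bounds of Acharya, Canonne and Tyagi [ACT].

**Accuracy forces curvature.** Put $d=\lfloor k/2\rfloor\ge k/3$ and $\beta=8\alpha\le1$. For $\theta\in[-\beta,\beta]^d$, let
$$p_\theta(2j-1)=\frac{1+\theta_j}k,\qquad p_\theta(2j)=\frac{1-\theta_j}k,$$
with mass $1/k$ on the last element if $k$ is odd. The distance of $p_\theta$ from uniform is $\|\theta\|_1/k$.

Let $A(\theta)$ be the acceptance probability, which is a polynomial in $\theta$. Fix a maximizer $\theta$ of
$$A(\theta)+\frac{\|\theta\|_2^2}{4\beta^2d}$$
over the cube. Comparing with the origin gives $A(\theta)\ge\frac23-\frac14>\frac13$. Hence $\|\theta\|_1/k\le\alpha$.

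Since $\beta d/(2k)>\alpha$, the set $J=\{j:|\theta_j|<\beta\}$ has at least $d/2$ elements. The second-order condition in these coordinates gives
$$\nabla_J^2A(\theta)\preceq-\frac{I}{2\beta^2d}. \tag{12}$$

**A formula for the Hessian.** Let $R_x$ be the law of one user's multiset on input $x$, and let $*$ denote the law of the union of independent multisets. Put
$$R_\theta=\sum_xp_\theta(x)R_x,\qquad T_x=R_\theta^{*(\lfloor n/2\rfloor-1)}*R_x,\qquad\psi_j=T_{2j-1}-T_{2j}.$$
Differentiating $R_\theta^{*n}$ twice gives
$$\partial_i\partial_jA(\theta)=\frac{n(n-1)}{k^2}\sum_{y,y'}a(y,y')\,\psi_i(y)\psi_j(y'). \tag{13}$$
Here $a(y,y')\in[0,1]$ is the probability of accepting the union of $y$ and $y'$, together with one more draw from $R_\theta$ if $n$ is odd.

**Privacy limits curvature.** By the privacy assumption, any two of the laws $T_x$ satisfy the $(\varepsilon,\delta)$ inequalities. Let $Q=T_1$. Clipping $T_x$ pointwise to $[e^{-\varepsilon}Q,e^\varepsilon Q]$ changes it by at most $2\delta$ in $\ell_1$. Since $e^\varepsilon-e^{-\varepsilon}\le3\varepsilon$, we can write
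$$\psi_j=\phi_jQ+r_j,\qquad|\phi_j|\le3\varepsilon,\qquad\|r_j\|_1\le4\delta.$$

Let $\phi=(\phi_j)_{j\in J}$ and $\Sigma=\mathbb E_Q[\phi\phi^{\mathsf T}]$. The trace of $\Sigma$ is at most $9\varepsilon^2|J|$. Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors with eigenvalue at most $18\varepsilon^2$. Its rank is at least $|J|/2\ge d/4$.

Taking the trace of (12) against $\Pi$ and using (13) gives
$$\frac1{8\beta^2}\le\frac{n^2}{k^2}\,\Big\|\sum_{i,j\in J}\Pi_{ij}\,\psi_i\otimes\psi_j\Big\|_1. \tag{14}$$

Substitute $\psi_j=\phi_jQ+r_j$ and bound the four resulting terms.

- With $y,y'$ independent draws from $Q$, the main term has norm
$$\mathbb E\,|\phi(y)^{\mathsf T}\Pi\phi(y')|\le\sqrt{\mathrm{tr}(\Pi\Sigma\Pi\Sigma)}\le18\varepsilon^2\sqrt d.$$
- Each of the two mixed terms has norm at most
$$4\delta\,\mathbb E_Q\|\Pi\phi\|_1\le4\delta\sqrt{d\,\mathrm{tr}(\Pi\Sigma)}\le4\sqrt{18}\,\varepsilon\delta d.$$
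- The last term has norm at most $16\delta^2\sum_{i,j}|\Pi_{ij}|\le16\delta^2d^{3/2}$.

These bounds sum to
$$\sqrt d\,\big(\sqrt{18}\,\varepsilon+4\delta\sqrt d\big)^2\le18\sqrt k\,(\varepsilon+\delta\sqrt k)^2.$$
With $\beta=8\alpha$, inequality (14) becomes $k^{3/2}\le96^2\,n^2\alpha^2(\varepsilon+\delta\sqrt k)^2$, which is the claim. ∎
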